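\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Arn}{\operatorname{Arn}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\ind}{\operatorname{ind}}

\title{Arnold's fixed point conjecture on complete intersections and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide the degenerate Arnold conjecture for every smooth complete intersection of complex dimension $d\geq3$, equipped with the Fubini--Study form. For a hypersurface of degree $m$, the conjecture holds if and only if $m=1$ or $m\geq 2d$. On the quintic threefold, the least number of fixed points of a Hamiltonian diffeomorphism is two. On a monotone compact Hermitian symmetric space, it is the minimal Chern number. The proofs combine a merging theorem of Jiao--Yuan with Hamiltonians of large oscillation, built from Seshadri constants and from root systems.
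\end{abstract}

\tableofcontents

\section{Introduction}

In 1965 Arnold proposed that a Hamiltonian diffeomorphism of a closed symplectic manifold $(M^{2d},\omega)$ has at least as many fixed points as a function must have critical points \cite{arnold}. No non-degeneracy is assumed on either side. Write $\Crit(M)$ for the least number of critical points of a function. Following \cite{bk}, write $\Arn(M)$ for the least number of fixed points of a Hamiltonian diffeomorphism. Short-time flows show that $\Arn(M)\leq\Crit(M)$, and the conjecture asserts equality. If $M$ is simply connected and $d\geq3$, then $\Crit(M)=d+1$, by the cup-length estimate and the work of Takens \cite{takens}.

There is a natural place to look for trouble. Variational methods produce distinct critical \emph{values} of the action functional, but action is only defined up to the areas of spheres. Two values that differ by such an area could belong to one fixed point. The classical results exclude this in various ways. They cover tori \cite{cz}, projective spaces \cite{fortune}, aspherical manifolds \cite{floer,hofer,ro}, and negative monotone manifolds of large minimal Chern number \cite{lo}. For many positive monotone manifolds, Floer, Givental and Schwarz obtained the weaker lower bound given by the minimal Chern number \cite{floer,givental,schwarz}.

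Counterexamples were found in 2026, on the quadric threefold \cite{openai} and on $S^2\times S^2$ \cite{jiao}. Blakey--Krutowski extended the first construction to several families of flag manifolds, and raised the problem of determining $\Arn(M)$ \cite{bk}. Jiao--Yuan then showed that fixed points can be merged when their actions and indices are compatible \cite{jy}. They deduced that $\Arn(M)\leq2$ if $d\geq3$ and some sphere of Chern number zero has sufficiently small positive area. A monotone manifold has no such sphere. If $b_2(M)=1$, one cannot be produced by perturbing $[\omega]$. Thus the most familiar projective manifolds were left undecided, and it is these that we study.

Projective manifolds will carry the Fubini--Study form, scaled so that lines have area one. The \emph{index} of a complete intersection of multidegree $(m_1,\dots,m_r)$ in $\CP^{d+r}$ is
\[
\iota=d+r+1-\sum m_i ,
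\]
so that $c_1=\iota[\omega]$.

\begin{theorem}\label{thm:ci}
Let $M$ be a smooth complete intersection of complex dimension $d\geq3$ and index $\iota$. Arnold's conjecture holds for $M$ if and only if $M$ is a linear subspace or $\iota\leq2-d$. In every other case, some Hamiltonian diffeomorphism of $M$ has at most $d$ fixed points.
\end{theorem}

\begin{remark}
L\^e--Ono proved the cup-length estimate for negative monotone manifolds of minimal Chern number at least $d$ \cite{lo}. Proposition \ref{prop:lower} shows that the bound $d+1$ persists down to minimal Chern number $d-2$. Theorem \ref{thm:ci} shows that it goes no further.
\end{remark}

\begin{corollary}
Arnold's conjecture fails on a smooth hypersurface of degree $m$ in $\CP^{d+1}$, $d\geq3$, exactly when $2\leq m\leq 2d-1$.
\end{corollary}

\begin{example}
Among threefolds in $\CP^4$, the conjecture fails in degrees $2,3,4,5$ and holds in all other degrees. In $\CP^5$ it fails for the hypersurface of degree $7$, whose canonical bundle is ample.
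\end{example}

For Calabi--Yau threefolds we find the exact answer.

\begin{theorem}\label{thm:cy}
If $M$ is a Calabi--Yau complete intersection threefold in projective space, such as the quintic, then $\Arn(M)=2$.
\end{theorem}

The upper bounds use very little about complete intersections.

\begin{theorem}\label{thm:projective}
Let $M\subset\CP^n$ be a smooth, non-linear, simply connected variety of dimension $d\geq3$ with torsion-free homology. Suppose that some $A\in H_2(M;\ZZ)$ has degree one and satisfies $3-d\leq c_1(A)\leq2d-2$. Then $\Arn(M)\leq d$. If, in addition, $M$ is not uniruled and $c_1(A)\leq1$, then $\Arn(M)\leq d-1$.
\end{theorem}

\begin{corollary}\label{cor:flag}
A flag manifold $G/P$ of complex dimension at least three, with its monotone invariant form, satisfies Arnold's conjecture if and only if it is a projective space.
\end{corollary}

Symmetry allows us to do much better, and to show that the classical lower bounds are optimal.

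\begin{theorem}\label{thm:hss}
Let $M$ be a Hermitian symmetric space of compact type, possibly reducible, with its monotone invariant form. Suppose that $\dim_{\mathbb C}M\geq3$. Then $\Arn(M)$ is the minimal Chern number of $M$.
\end{theorem}

\begin{example}
The theorem gives
\[
\Arn(Gr(k,n))=n,\qquad \Arn(LG(n,2n))=n+1,\qquad \Arn(OG(n,2n+1))=2n .
\]
For the last two families, the upper bounds of \cite{bk} are quadratic in $n$. On a monotone product $\CP^{n_1}\times\dots\times\CP^{n_r}$ the answer is $\gcd(n_i+1)$, which is Floer's bound \cite{floer}. In particular, monotone $\CP^1\times\CP^2$ has a Hamiltonian diffeomorphism with a single fixed point.
\end{example}

All of our upper bounds rest on the merging theorem from the recent preprint \cite{jy}, which we state as Theorem \ref{thm:merge} and do not reprove. Our task is to create the coincidences of action that it requires when no small period is available. We do not treat complex surfaces. Nor do we determine $\Arn(M)$ for most of the complete intersections on which the conjecture fails.

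\subsection{Outline of paper}
Section \ref{sec:floer} collects the Floer theory that we need and states the merging theorem. Section \ref{sec:aux} constructs the basic Hamiltonians and sketches the argument. We prove Theorem \ref{thm:ci} in Section \ref{sec:ci}, Theorems \ref{thm:cy} and \ref{thm:projective} in Section \ref{sec:other}, and Theorem \ref{thm:hss} in Section \ref{sec:hss}. The Appendix contains a lemma from Morse theory.

\section{Floer theory and merging}\label{sec:floer}

Throughout, $(M,\omega)$ is closed and connected, of real dimension $2d\geq6$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=dH$. A \emph{ball of capacity $r$} in $M$ is a symplectically embedded copy of $\{z\in\mathbb C^d:\pi|z|^2\leq r\}$.

\subsection{Spectral invariants}
In this subsection, assume that $M$ is weakly monotone and that $\omega(\pi_2(M))$ is discrete. Coefficients are rational. We normalize so that a critical point $v$ of a $C^2$-small Morse function $H$, with its constant capping, has action $H(v)$ and degree $\ind(v)$, its Morse index. Attaching a sphere $A$ to a capped orbit $\bar x$ gives a capped orbit $\bar x\#A$. This lowers the action by $\omega(A)$ and the degree by $2c_1(A)$.

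Let $H$ be a time-dependent Hamiltonian whose time-one map has finitely many fixed points. Each non-zero homogeneous quantum homology class $\beta$ has a spectral invariant $c(\beta,H)$. We use the following standard facts \cite{schwarz,gg09,gg10}.

\begin{enumerate}
\item[(F1)] We have $|c(\beta,H)-c(\beta,0)|\leq\max|H|$. If $\beta=\sum\beta_Ae^A$ with $\beta_A\in H_*(M)$, where $e^A$ has degree $-2c_1(A)$, then $c(\beta,0)=\max\{-\omega(A):\beta_A\neq0\}$.
\item[(F2)] The number $c(\beta,H)$ is the action of a capped orbit $\bar x$ whose local Floer homology $HF_*(\bar x)$ is non-zero in the degree of $\beta$.
\item[(F3)] If $u\in H_{<2d}(M)$ and $u*\beta\neq0$, then $c(u*\beta,H)<c(\beta,H)$ \cite[Proposition 6.2]{gg09}.
\item[(F4)] Let $2m$ be the algebraic multiplicity of the eigenvalue $1$ of the linearized return map of $x$. There are an integer $s$ and a function $F$ on $\RR^{2m}$, with an isolated critical point at $0$, such that $HF_k(\bar x)$ is the local Morse homology $HM_{k-s}(F,0)$. If $m=d$, then $s$ is the mean index of $\bar x$, which is even \cite[Sections 3--4]{gg10}.
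\end{enumerate}

\begin{lemma}\label{lem:width}
If $HF_*(\bar x)$ is non-zero in two distinct even degrees, then these degrees differ by at most $2d-4$.
\end{lemma}

\begin{proof}
Take $F$ as in (F4). The group $HM_*(F,0)$ is non-zero in degree $0$ or $2m$ only at a local extremum, and it is then concentrated in that degree. In our situation it is therefore supported in $[1,2m-1]$. If $m<d$, this interval has length at most $2d-4$. If $m=d$, the shift $s$ is even, so the two degrees correspond to even integers in $[2,2d-2]$.
\end{proof}

\subsection{Merging fixed points}
Call a Morse function $H$ \emph{slow} if neither its flow, nor its linearized flow at any critical point, has a non-constant periodic orbit of period at most one. The fixed points of the time-one map are then the critical points of $H$. They are stationary, and they are non-degenerate for $tH$ whenever $0<t\leq1$. With the constant capping, a critical point $v$ thus has action $H(v)$ and Conley--Zehnder index $\ind(v)-d$, just as for a $C^2$-small function.

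The next statement is the case of \cite[Propositions 2.6 and 2.8]{jy} in which the initial Hamiltonian is slow. The forest appearing there is obtained by choosing a spanning tree for each class. A related merging strategy of Abouzaid--Shelukhin is reported in \cite{bk}.

\begin{theorem}[Jiao--Yuan]\label{thm:merge}
Let $H$ be a slow Morse function on $M^{2d}$, $d\geq3$. Partition its critical points into $r$ classes, and assign an integer $j_v$ to each critical point $v$. Suppose that
\begin{enumerate}
\item[(i)] the number $i_v=\ind(v)-2j_v$ lies in $[1,2d-2]$ for every $v$, and
\item[(ii)] whenever $v$ and $w$ are in the same class, some $A\in\pi_2(M)$ satisfies
\[
\omega(A)=H(v)-H(w),\qquad c_1(A)=j_v-j_w .
\]
\end{enumerate}
Then $M$ has a Hamiltonian diffeomorphism with exactly $r$ fixed points.
\end{theorem}

\section{Auxiliary Hamiltonians and a proof sketch}\label{sec:aux}

\subsection{The Hamiltonians}
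Assume that $M$ is simply connected and has torsion-free homology. By Lemma \ref{lem:morse} in the Appendix, $M$ has a Morse function $f$ with the following properties. It has one critical point $p_-$ of index $0$, one critical point $p_+$ of index $2d$, and none of index $1$ or $2d-1$. Every critical point satisfies
\[
f(v)=\lceil\ind(v)/2\rceil .
\]
For $1\leq k\leq d-1$, let $P_k$ be the set of critical points of index $2k-1$ or $2k$. Note that all points of $P_1$ have index $2$.

We separate $p_\pm$ from the remaining critical points by radial bumps, as in Hofer--Zehnder's lower bound for the capacity of a ball \cite{hz}.

\begin{lemma}\label{lem:bump}
Suppose that $M$ contains disjoint balls $B_\pm$ of capacities $r_\pm$, and fix $0<s_\pm<r_\pm$. For every sufficiently small $\epsilon>0$ and all $b_\pm\in[0,s_\pm]$, there is a slow Morse function $H$ whose critical points and indices are, up to a diffeomorphism, those of $f$, and for which
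\[
H(p_-)=-b_-,\qquad H|_{P_k}=\epsilon k,\qquad H(p_+)=\epsilon d+b_+ .
\]
\end{lemma}

\begin{proof}
By the Morse lemma, for small $\delta>0$ there are disjoint smoothly embedded discs around $p_\pm$, parametrized by $\{\pi|z|^2\leq r_\pm\}$, on which
\[
f=d-\delta\pi|z|^2\qquad\text{and}\qquad f=\delta\pi|z|^2 ,
\]
respectively. Composing with reflections, we may take both parametrizations to preserve orientation. The disc theorem provides a diffeomorphism of $M$ carrying them to the given symplectic parametrizations of $B_\pm$. We may therefore assume that $f$ is given by these formulas on $B_\pm$.

As $s_\pm<r_\pm$, there are non-increasing functions $\beta_\pm:[0,r_\pm]\to[0,1]$, equal to $1$ near $0$ and to $0$ near $r_\pm$, with $s_\pm|\beta_\pm'|<1$. View $\beta_\pm(\pi|z|^2)$ as a function on $M$ supported in $B_\pm$, and set
\[
H=\epsilon f+b_+\beta_+(\pi|z|^2)-b_-\beta_-(\pi|z|^2).
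\]
On either ball, $H=g(\pi|z|^2)$ with
\[
0<\epsilon\delta\leq|g'|\leq\epsilon\delta+s_\pm\max|\beta'_\pm|<1
\]
once $\epsilon$ is small. The ball is invariant, its center is its only critical point, and every other orbit in it has period $1/|g'|>1$.

Orbits outside the balls are orbits of $\epsilon f$, and $H-\epsilon f$ is constant near each critical point. Since $\epsilon f$ is slow for small $\epsilon$, so is $H$.
\end{proof}

\subsection{Sketch of proof}
When $b_\pm=0$, the function $H$ has $d+1$ critical levels, and merging within each level leaves $d+1$ fixed points. To lose one more, two levels must differ by the area of a sphere. On a complete intersection the smallest positive area is $1$. There are two ways to reach it.
\begin{enumerate}
\item Two disjoint balls of capacity greater than $1/2$ let us place $p_+$ exactly one unit above $p_-$. Their indices are compatible when $\iota\geq2$.
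\item One ball of capacity greater than $1$ lets us place $p_+$ exactly one unit above $P_{d-1}$. Their indices are compatible when $3-d\leq\iota\leq1$.
\end{enumerate}
The first configuration exists as soon as $M$ is non-linear. The second exists as soon as $M$ is not covered by lines, which is the case when $\iota\leq1$. Finally, when $\iota\leq2-d$, Lemma \ref{lem:width} forbids any two levels from sharing a fixed point.

\section{Proof of Theorem \ref{thm:ci}}\label{sec:ci}

\subsection{Fewer fixed points from large balls}

\begin{proposition}\label{prop:upper}
Let $M$ be simply connected with torsion-free homology. Let $A\in\pi_2(M)$ have area $a>0$ and Chern number $c$.
\begin{enumerate}
\item If $2\leq c\leq2d-2$ and $M$ contains two disjoint balls of total capacity greater than $a$, then $\Arn(M)\leq d$.
\item If $3-d\leq c\leq1$ and $M$ contains a ball of capacity greater than $a$, then $\Arn(M)\leq d$.
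\item If $3-d\leq c\leq1$ and $M$ contains two disjoint balls, each of capacity greater than $a$, then $\Arn(M)\leq d-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:merge} to a function from Lemma \ref{lem:bump}. Unless stated otherwise, each $P_k$ is a class and $j_v=k-1$ on it. Then $i_v\in\{1,2\}$, and (ii) holds within $P_k$ with the trivial sphere.

(1) Choose $s_++s_->a$, then $\epsilon$ small, and then $b_\pm$ with $b_++b_-=a-\epsilon d$. This gives $H(p_+)-H(p_-)=a$. Make $\{p_+,p_-\}$ a class and require $j_{p_+}-j_{p_-}=c$, so that (ii) holds with the sphere $A$. The numbers $i_{p_\pm}$ are even, and
\[
|i_{p_+}-i_{p_-}|=|2d-2c|\leq2d-4 .
\]
Adding the same integer to $j_{p_+}$ and $j_{p_-}$, we make the smaller of $i_{p_\pm}$ equal to $2$. Then (i) holds. There are $d$ classes.

(2) Let $B_+$ be the given ball and $B_-$ any small ball disjoint from it. Take $s_+=a$, $b_+=a-\epsilon$ and $b_-=0$. Then $H(p_+)-H|_{P_{d-1}}=a$. Add $p_+$ to the class $P_{d-1}$ and set $j_{p_+}=d-2+c$. Condition (ii) holds with the sphere $A$, and
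\[
i_{p_+}=4-2c\in[2,2d-2].
\]
Let $p_-$ form its own class, with $j_{p_-}=-1$ and $i_{p_-}=2$. There are again $d$ classes.

(3) Proceed as in (2), but with $s_-=a$ and $b_-=a-\epsilon$, so that also $H|_{P_1}-H(p_-)=a$. Since $d\geq3$, the sets $P_1$ and $P_{d-1}$ are disjoint. Add $p_-$ to the class $P_1$. Keep $j_{p_-}=-1$, and redefine $j_v=c-1$ for $v\in P_1$. Condition (ii) holds with the sphere $A$. Each $v\in P_1$ has index $2$, so $i_v=4-2c\in[2,2d-2]$. There are $d-1$ classes.
\end{proof}

\subsection{Balls in projective manifolds}
Let $M\subset\CP^n$ be smooth, with hyperplane class $L$. Blow up distinct points of $M$, and denote by $E_p$ the exceptional divisor over $p$. We use a theorem of McDuff--Polterovich: if $L-\sum r_pE_p$ is ample, then $M$ contains disjoint balls of capacities $r_p$ \cite{mp}; see also \cite{biran} and \cite[Section 5.1]{laz}. Ampleness is an open condition, so the capacities can even be taken slightly larger than $r_p$. Recall also that a semi-ample divisor is ample if it has positive degree on every curve.

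\begin{lemma}\label{lem:balls}
\leavevmode
\begin{enumerate}
\item If $M$ is not linear, it contains two disjoint balls of capacity greater than $1/2$.
\item If $M$ is not covered by lines, it contains a ball of capacity greater than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $L-E_p$ defines the projection from $p$, so it is base-point free. It is positive on curves in $E_p$. On the strict transform of an irreducible curve $C\subset M$ it has degree $\deg C-\operatorname{mult}_pC$, which vanishes only if $C$ is a line through $p$.

For (2), choose $p$ on no line of $M$. Then $L-E_p$ is ample.

For (1), choose $p$ and $q$ so that the line joining them does not lie in $M$. The divisor $(L-E_p)+(L-E_q)$ is base-point free and positive on every curve. Hence $L-\frac12E_p-\frac12E_q$ is ample.
\end{proof}

\subsection{The lower bound}
The argument below is the usual Lusternik--Schnirelmann chain, as in \cite{lo,schwarz}, sharpened by the parity in Lemma \ref{lem:width}.

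\begin{proposition}\label{prop:lower}
Suppose that $\omega(\pi_2(M))=\ZZ$ and that $c_1=-N[\omega]$ on $\pi_2(M)$.
\begin{enumerate}
\item If $N\geq d-2$, then $\Arn(M)\geq d+1$.
\item If $N=0$, then $\Arn(M)\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $M$ is weakly monotone. Let $H$ generate a map with finitely many fixed points. Choose $u\in H_{2d-2}(M;\QQ)$ with non-zero $d$-fold intersection product; a rational class close to the dual of $[\omega]$ will do. For $0\leq k\leq d$, the quantum power $u^k$ is the classical power plus terms of positive area, so it is non-zero. By (F3), the numbers $c_k=c(u^k,H)$ satisfy
\[
c_0>c_1>\dots>c_d .
\]
By (F2), there are capped orbits $\bar x_k$ of action $c_k$ with $HF_{2d-2k}(\bar x_k)\neq0$.

Suppose that $\bar x_k$ and $\bar x_l$ have the same underlying orbit, with $k<l$. Then $\bar x_l=\bar x_k\#A$ for a sphere $A$ of area $a=c_k-c_l$, a positive integer. As $c_1(A)=-Na$, the group $HF_*(\bar x_k)$ is non-zero in degree $2d-2l-2Na$, as well as in degree $2d-2k$. Lemma \ref{lem:width} gives
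\[
(l-k)+Na\leq d-2 .
\]
If $N\geq d-2$, this is impossible, and the $d+1$ orbits are distinct. If $N=0$, it is impossible for $k=0$ and $l=d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ci}}

\begin{proof}
By the Lefschetz hyperplane theorem and Poincar\'e duality, $M$ is simply connected and has torsion-free homology. Moreover, $\pi_2(M)$ is generated by a class $A$ with $\omega(A)=1$ and $c_1(A)=\iota$. We have $\Crit(M)=d+1$.

If $M$ is linear, the conjecture is Fortune's theorem \cite{fortune}. If $\iota\leq2-d$, it is Proposition \ref{prop:lower}(1). Assume from now on that $M$ is not linear and that $\iota\geq3-d$. Then $\iota\leq d\leq 2d-2$.

If $\iota\geq2$, Lemma \ref{lem:balls}(1) and Proposition \ref{prop:upper}(1) give $\Arn(M)\leq d$.

If $\iota\leq1$, then $M$ is not covered by lines. Indeed, a line through a general point has globally generated normal bundle \cite[II.3]{kollar}, and hence Chern number at least $2$. Now Lemma \ref{lem:balls}(2) and Proposition \ref{prop:upper}(2) give $\Arn(M)\leq d$.
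\end{proof}

\section{Other projective manifolds}\label{sec:other}

To lose a second fixed point we need a second large ball.

\begin{lemma}\label{lem:twoballs}
If a smooth variety $M\subset\CP^n$ is not uniruled, it contains two disjoint balls of capacity greater than $1$.
\end{lemma}

\begin{proof}
The lines and conics in $M$ sweep out a proper closed subset. Since $M$ is not linear, it lies in none of its embedded tangent spaces. We can therefore choose points $p,q$ lying on no line or conic of $M$, with $q\notin T_pM$ and $p\notin T_qM$. The line $\ell$ through $p$ and $q$ is tangent to $M$ at neither point, and it meets $M$ in a finite set.

We show that $D=L-E_p-E_q$ is ample. The hyperplanes containing $\ell$ give a subsystem of $|D|$ with finitely many base points. By Zariski's theorem, $D$ is semi-ample \cite[Remark 2.1.32]{laz}. It is positive on curves in the exceptional divisors. Suppose that it has degree zero on the strict transform of an irreducible curve $C\subset M$, so that
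\[
\deg C=\operatorname{mult}_pC+\operatorname{mult}_qC .
\]
Choose $x\in C\setminus\ell$. A hyperplane containing $\ell$ and $x$ must contain $C$, since otherwise it would meet $C$ in more than $\deg C$ points, counted with multiplicity. Thus $C$ lies in the plane $\Pi$ spanned by $\ell$ and $x$.

If $C$ were singular at $p$, its Zariski tangent space there would be $\Pi$, and we would have $q\in\Pi\subset T_pM$. So $\operatorname{mult}_pC\leq1$, and likewise $\operatorname{mult}_qC\leq1$. It follows that $C$ is a line or a conic through $p$ or $q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:projective}]
The class $A$ is spherical by the Hurewicz theorem. If $c_1(A)\geq2$, apply Lemma \ref{lem:balls}(1) and Proposition \ref{prop:upper}(1).

If $M$ is covered by lines, take a line through a general point. Its normal bundle is a globally generated subbundle of $\mathcal O(1)^{n-1}$. Its Chern number therefore lies in $[2,d+1]\subset[2,2d-2]$, and we may use it in place of $A$ in the previous case.

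Otherwise $c_1(A)\leq1$ and $M$ is not covered by lines, so Lemma \ref{lem:balls}(2) and Proposition \ref{prop:upper}(2) apply. The last assertion follows from Lemma \ref{lem:twoballs} and Proposition \ref{prop:upper}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cy}]
A variety with trivial canonical bundle is not uniruled. Theorem \ref{thm:projective} applies with $d=3$ and $c_1(A)=0$, giving $\Arn(M)\leq2$. Proposition \ref{prop:lower}(2) gives $\Arn(M)\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flag}]
A flag manifold is simply connected and has only even-dimensional cells. Write $c_1=NL$ with $L$ primitive. Then $L$ is very ample, and the monotone invariant form is a multiple of the Fubini--Study form of the equivariant embedding given by $L$. A class of degree one has Chern number $N$, and $1\leq N\leq d+1\leq2d-2$. Now apply Theorem \ref{thm:projective}, or \cite{fortune} if the embedding is linear.
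\end{proof}

\section{Fixed points from rotations}\label{sec:hss}

Let $M$ be as in Theorem \ref{thm:hss}, scaled so that $[\omega]=c_1$. If $N$ is the minimal Chern number, the areas of spheres form the group $N\ZZ$. We will find a slow function whose critical values are equal to half of their indices. All of its levels then fall into $N$ cosets of $N\ZZ$, and within each coset the indices match perfectly. Rotations by regular elements were used by Caviedes Castro to estimate Hofer--Zehnder capacities of coadjoint orbits \cite{cc}. Here one particular element is needed.

\begin{lemma}\label{lem:rotation}
There is a slow Morse function $H$ on $M$, with only even indices, such that $H(v)=\frac12\ind(v)$ at every critical point.
\end{lemma}

\begin{proof}
Realize $M$ as an adjoint orbit of a compact semisimple group with maximal torus $T$. View the roots as real linear forms on $\mathfrak t$, so that $\exp(\xi)$ acts on the root space of $\alpha$ by $e^{2\pi i\alpha(\xi)}$. Since $M$ is Hermitian symmetric, the orbit may be chosen so that $\alpha(v)\in\{0,\pm1\}$ for all roots $\alpha$ and all $v\in M\cap\mathfrak t$. These points $v$ are the fixed points of $T$. The weights of $T_vM$ are the $d$ roots with $\alpha(v)=1$.

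Let $\rho$ be half the sum of the positive roots, let $K=\sum_\alpha\alpha\otimes\alpha$ be the Killing form, and let $\langle\cdot,\cdot\rangle$ be the dual form. Define $\xi\in\mathfrak t$ by
\[
K(\xi,\cdot)=2\rho .
\]
Let $\alpha$ be a positive root, and $\theta$ the highest root of its simple factor. The Casimir element acts as the identity on the adjoint representation, which says that $\langle\theta,\theta+2\rho\rangle=1$. Hence
\begin{equation}\label{eq:alcove}
0<\alpha(\xi)=\langle\alpha,2\rho\rangle\leq\langle\theta,2\rho\rangle<1 .
\end{equation}

Let $H$ be the Hamiltonian of the one-parameter group $\exp(\pm t\xi)$, with the sign chosen so that, in equivariant Darboux coordinates at $v$,
\[
H=H(v)+\pi\sum_{\alpha(v)=1}\alpha(\xi)\,|z_\alpha|^2 .
\]
By \eqref{eq:alcove}, for $0<t\leq1$ the element $\exp(t\xi)$ fixes only $\mathfrak t$ in the Lie algebra. So it fixes only the points $v$ in $M$, and these are non-degenerate. Thus $H$ is a slow Morse function. Its index at $v$ is $2n_v$, where $n_v$ is the number of negative roots with $\alpha(v)=1$.

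Since $[\omega]=c_1$, the equivariant extensions of these two classes differ by a constant. Restricting them to the fixed points shows that
\[
H(v)+\sum_{\alpha(v)=1}\alpha(\xi)
\]
does not depend on $v$. On the other hand,
\[
\sum_{\alpha(v)=1}\alpha(\xi)=\frac12\sum_\alpha\alpha(v)\alpha(\xi)=\frac12K(v,\xi)=\frac12\sum_{\alpha>0}\alpha(v)=\frac d2-n_v .
\]
After adding a constant to $H$, we have $H(v)=n_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hss}]
Take $H$ from Lemma \ref{lem:rotation}. Partition its critical points by the residue of $H(v)$ modulo $N$, and set $j_v=H(v)-1$. Then $i_v=2$ for every $v$. If $v$ and $w$ lie in the same class, there is a sphere $A$ with
\[
\omega(A)=c_1(A)=H(v)-H(w)=j_v-j_w .
\]
Theorem \ref{thm:merge} gives $\Arn(M)\leq N$.

The reverse inequality is a case of Schwarz's estimate \cite[Corollary 1.3]{schwarz}, and we include the short argument. Let $u$ be dual to $[\omega]$. It is a positive combination of Schubert divisors. The quantum product of two Schubert classes is non-zero and has non-negative coefficients \cite{fw}, so $u^k\neq0$ for every $k$. The class $u^k$ has degree $2d-2k$, so each of its terms $\beta_Ae^A$ satisfies $\omega(A)=c_1(A)\leq k$.

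Let $G$ be a Hamiltonian whose time-one map has $r<\infty$ fixed points, and put $c_k=c(u^k,G)$. By (F1),
\[
c_k\geq-k-\max|G| .
\]
By (F2) and (F3), the sequence $c_k$ is strictly decreasing and takes values in at most $r$ cosets of $N\ZZ$. Two of any $r+1$ consecutive terms lie in the same coset, so $c_{k+r}\leq c_k-N$. Therefore
\[
-lr-\max|G|\leq c_{lr}\leq c_0-lN
\]
for every $l\geq1$, and $r\geq N$.
\end{proof}

\appendix
\section{Morse functions with few critical levels}

The following lemma is a routine consequence of Smale's handle theory.

\begin{lemma}\label{lem:morse}
Let $M$ be a closed simply connected manifold of dimension $2d\geq6$ with torsion-free homology. Then $M$ has a Morse function $f$ with exactly $b_i(M)$ critical points of each index $i$, such that $f(v)=\lceil\ind(v)/2\rceil$ at every critical point.
\end{lemma}

\begin{proof}
By Smale's theorem there is a Morse function with $b_i(M)$ critical points of index $i$ \cite[Section 6]{smale}. We may take it to be self-indexing. It has no critical points of index $1$ or $2d-1$, and its Morse differential vanishes.

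Fix $2\leq k\leq d-1$, and let $V$ be the level set between the critical points of indices $2k-1$ and $2k$. It is obtained from $S^{2d-1}$ by surgeries of codimension at least three, along spheres of positive dimension, so it is simply connected. It contains the attaching spheres of the $2k$-handles, of dimension $2k-1\geq3$. It also contains the belt spheres of the $(2k-1)$-handles, of dimension $2d-2k\geq2$. Every algebraic intersection number between the two families is zero.

If $k<d-1$, all of these spheres have codimension at least three in $V$. If $k=d-1$, the attaching spheres have codimension two. Their complement is then diffeomorphic to the complement of finitely many circles in the next level set, which is $S^{2d-1}$, and so it is simply connected. In both cases the Whitney trick makes the two families disjoint \cite[Theorem 6.6]{milnor}.

We realize this isotopy by changing the gradient-like vector field near $V$. No trajectory now joins a critical point of index $2k$ to one of index $2k-1$, so all of these points can be moved to a single level \cite[Theorem 4.1]{milnor}. The modifications for different $k$ take place in disjoint regions. Composing with an increasing diffeomorphism of $\RR$ gives $f$.
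\end{proof}

\end{document}
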